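\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{propo}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{hyp}[theo]{Assumption}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ex}[theo]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\numberwithin{equation}{section}

\title{Long-range correlations and averaging for lattice gases without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study conservative particle systems on $\Z^d$ in which particles jump symmetrically along each axis, at a rate depending on the axis and on the nearby configuration. In general these systems are neither reversible nor attractive, and their invariant measures are unknown. For all such rates close enough to those of independent random walks, we classify the stationary states and prove that their two-point function has the quadrupole decay $|x|^{-d}$ predicted by Garrido, Lebowitz, Maes and Spohn, with the predicted amplitude. We also prove the diffusive hydrodynamic limit, with a polynomial order of convergence, in every dimension.
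\end{abstract}

\maketitle

\section{Introduction}

We consider a gas of particles on $\Z^d$, with $\eta(x)$ particles at site $x$, whose generator is
\begin{equation}\label{gen}
LF(\eta)=\sum_{x\in\Z^d}\sum_{i=1}^d\sum_{\pm}g_i(\tau_x\eta)\big(F(\eta-\delta_x+\delta_{x\pm e_i})-F(\eta)\big),\qquad g_i(\eta)=\eta(0)+b_i(\eta),
\end{equation}
where $\tau_x\eta=\eta(x+\cdot)$. The interaction $b_i$ has range $R$, vanishes when the origin is empty, and changes by at most $a$ when a particle is added; see Assumption \ref{hyp}. If $a=0$, the particles are independent random walks, and the product Poisson measures $\pi_\rho$ of density $\rho\geq0$ are invariant.

This system has two time scales. The density is conserved and varies slowly, while the other local quantities should relax quickly to a stationary state $\mu_\rho$ determined by the local density. The \emph{averaging principle} then suggests replacing $g_i$ by $\Phi_i(\rho)=\mu_\rho(g_i)$, which gives the hydrodynamic equation
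\begin{equation}\label{pde}
\partial_t\rho=\sum_{i=1}^d\partial_i^2\Phi_i(\rho).
\end{equation}
The obstacle is that nothing is known \emph{a priori} about $\mu_\rho$. When $a>0$, the dynamics in general violates detailed balance and does not preserve the order between configurations.

The same heuristics predicts that $\mu_\rho$ is very different from $\pi_\rho$, however small $a$ is. If one linearizes \eqref{pde} and adds the noise of the jumps, the stationary structure factor is $\sum_i\Phi_i(\rho)k_i^2/\sum_i\Phi_i'(\rho)k_i^2$. Under detailed balance, the Einstein relation makes this ratio constant. Otherwise it should generically be discontinuous at $k=0$, so that correlations decay only like $|x|^{-d}$. This prediction of generic long-range correlations was made in 1990 by Garrido, Lebowitz, Maes and Spohn \cite{GLMS} and by Grinstein, Lee and Sachdev \cite{GLS}. Maes and Redig \cite{MR} studied it, by a perturbation expansion, for the systems \eqref{gen} in which $b_i$ depends only on $\eta(0)$.

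We prove these predictions for all $a\leq a_0$, where $a_0>0$ depends only on $d$ and $R$. The first theorem identifies the stationary states and the averaged coefficients.

\begin{theo}[Stationary states]\label{thstat}
Assume $a\leq a_0$. For each $\rho\geq0$, the law at time $t$ of the process started from $\pi_\rho$ converges weakly, as $t\to\infty$, to an invariant measure $\mu_\rho$. This measure is translation invariant, is mixing under translations, and has density $\rho$. Every invariant probability measure $\mu$ with $\sup_x\mu(\eta(x))<\infty$ is a mixture of the $\mu_\rho$. The functions $\Phi_i(\rho)=\mu_\rho(g_i)$ are of class $C^1$, and $|\Phi_i'-1|\leq 1/(2d)$.
\end{theo}

The main result gives the decay of correlations. For $\rho>0$, set
$$\kappa_i=\Phi_i'(\rho),\qquad \chi_i=\frac{\Phi_i(\rho)}{\Phi_i'(\rho)},\qquad |x|_\rho^2=\sum_{i=1}^d\frac{x_i^2}{\kappa_i},$$
and let $\omega_d$ be the area of the unit sphere of $\R^d$.

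\begin{theo}[Long-range correlations]\label{thcorr}
Assume $a\leq a_0$, $d\geq2$ and $\rho>0$. As $|x|\to\infty$,
\begin{equation}\label{quad}
\Cov_{\mu_\rho}(\eta(0),\eta(x))=\frac{1}{\omega_d\sqrt{\kappa_1\cdots\kappa_d}\,|x|_\rho^{d}}\sum_{i=1}^d\chi_i\Big(1-\frac{d\,x_i^2}{\kappa_i|x|_\rho^2}\Big)+O\big(|x|^{-d-1/40}\big).
\end{equation}
The leading term vanishes identically if and only if $\chi_1=\dots=\chi_d$. If $b_i=a\beta_i$ with fixed functions $\beta_i$, and $B_i(\rho)=\pi_\rho(\beta_i)$, then as $a\to0$
\begin{equation}\label{ampl}
\chi_i=\rho+a\big(B_i(\rho)-\rho B_i'(\rho)\big)+o(a).
\end{equation}
\end{theo}

Thus the correlations are not absolutely summable for small $a>0$ as soon as the explicit numbers $B_i(\rho)-\rho B_i'(\rho)$ are not all equal; see Example \ref{example}.

The last theorem justifies \eqref{pde}. For a process $\eta^N$, we write $\varrho_t^N(u)=\eta^N_{N^2t}(\lfloor Nu\rfloor)$, $u\in\R^d$.

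\begin{theo}[Hydrodynamic limit]\label{thhydro}
Assume $a\leq a_0$. Let $t_0,K>0$, $0\leq\rho_0\in L^2(\R^d)$ and $\varphi\in C_c^2(\R^d)$. Equation \eqref{pde} has a unique weak solution $\rho\in L^2((0,t_0)\times\R^d)$ with initial condition $\rho_0$. There exists $C>0$ such that, for any $N\geq1$ and any random configuration $\eta_0^N$ supported in $\{|x|\leq KN\}$ with $\sup_x\E\,\eta_0^N(x)^2\leq K$,
$$\sup_{t\leq t_0}\E\big|\la\varrho_t^N-\rho_t,\varphi\ra\big|\leq C\big(N^{-1/11}+\E\|\varrho_0^N-\rho_0\|_{H^{-1}(\R^d)}\big).$$
\end{theo}

The parameter $a$ is fixed when $|x|$ or $N$ goes to infinity, and the initial condition need not be in local equilibrium. We have not optimized the exponents. Our proof does need the smallness of $a$ and the equality of the rates in the directions $\pm e_i$, which makes the system of gradient type. It does not cover exclusion dynamics, for which the same prediction is made in \cite{GLMS}.

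For translation invariant stationary states, the decay $|x|^{-d}$ is supported by simulations and low order expansions \cite{ZWLV,GLMS,CGLV,MR}, and by phenomenological or kinetic theories \cite{vB,GLS,BE}. Power laws can also be computed in special models where the equation for the two-point function is closed, see for instance \cite{HCMP}. We know of no earlier proof of \eqref{quad} for a particle system whose correlation equations are not closed.

As for diffusive hydrodynamic limits, the entropy methods of \cite{GPV,Yau} require explicit invariant measures for the dominant part of the generator. So do the recent quantitative results \cite{JM,FGW,MMM,LS}. The closest to ours is \cite{MMM}, which also uses Lipschitz estimates on the semigroup; it treats reversible attractive zero-range processes, with a polynomial rate for $d=1$ and a logarithmic rate for $d=2$. Without explicit invariant measures, limits are known for attractive systems in the Euler scale, see for instance \cite{BGRS}. Theorem \ref{thhydro} uses neither explicit invariant measures nor attractiveness.

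Our strategy comes from the proof by Br\'ehier \cite{Br} of the weak order in averaging for SPDEs, which extends the expansions of \cite{KY} to infinite dimension. There, the solution of the Kolmogorov equation is compared with the solution of the averaged problem, by means of a corrector which is a time integral of the semigroup applied to a centered function. All the terms are controlled through first and second variation processes, uniformly over finite dimensional approximations. We follow this scheme, with the number of particles in the role of the dimension.

In \cite{Br} the fast equation mixes exponentially. Here there is no separate fast equation, and mixing has to be deduced from the derivative estimates themselves. The new ingredient is identity \eqref{key}. It leads to signed variation processes, which solve discrete heat equations with a small second order perturbation and a small conservative noise. This noise is a likelihood ratio term, in the spirit of the Bismut--Elworthy--Li formula \cite{EL}. We estimate these processes by a perturbation argument of Cordes--Nirenberg type, using power weights as in Stein \cite{St}. The idea of computing a covariance by homogenizing a linearized equation comes from the study of reversible gradient fields \cite{NS,CS}.

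Section \ref{prel} contains the notations and the statement of the derivative estimates, Lemma \ref{main}. The three theorems are deduced from this lemma in Sections \ref{secstat}, \ref{seccorr} and \ref{sechydro}. The lemma itself is proved in Section \ref{secmain} and in the Appendix.

\section{Preliminaries}\label{prel}

\subsection{Assumptions and notations}

\subsubsection{Test functions}
The state space $\Omega$ is the set of $\eta:\Z^d\to\{0,1,\dots\}$ such that $\|\eta\|=\sum_x(1+|x|)^{-d-1}|\eta(x)|$ is finite. We denote by $\cL$ the space of real functions on $\Omega$ which are Lipschitz for $\|\cdot\|$, and we set
$$D_yF(\eta)=F(\eta+\delta_y)-F(\eta),\qquad \tau_xF(\eta)=F(\tau_x\eta).$$
An \emph{observable} is a function $f\in\cL$ which depends on finitely many coordinates. An example is $f_0(\eta)=\eta(0)$.

\subsubsection{Assumptions on the rates}

\begin{hyp}\label{hyp}
For each $i$, the function $b_i$ depends only on $(\eta(y))_{|y|\leq R}$, vanishes if $\eta(0)=0$, and satisfies $|D_yb_i(\eta)|\leq a$ for all $y$ and $\eta$.
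\end{hyp}

We always take $a\leq 1/2$. Since $|b_i|\leq a\eta(0)$, we have $\frac12\eta(0)\leq g_i\leq\frac32\eta(0)$.

\begin{ex}\label{example}
Let $d\geq2$ and $b_2=\dots=b_d=0$.
\begin{itemize}
\item The choice $b_1=a1_{\{\eta(0)\geq1\}}$ gives an anisotropic zero-range process. Here $B_1-\rho B_1'=1-(1+\rho)e^{-\rho}>0$. For every $\rho>0$, the leading term of \eqref{quad} is therefore nonzero when $a>0$ is small.
\item The choice $b_1=-a1_{\{\eta(0)\geq1,\ \eta(2e_1)\geq1\}}$ gives a process which is not attractive: adding a particle at $2e_1$ to $\delta_0$ lowers the rate at which the site $-e_1$ is filled. Here $B_1=-(1-e^{-\rho})^2$, and the same conclusion holds unless $e^\rho=1+2\rho$.
\end{itemize}
\end{ex}

A \emph{jump} is a pair $j=(x,e)$ with $e=\pm e_i$. Its rate is $c_j=\tau_xg_i$. If $\eta(x)\geq1$ we put
\begin{equation}\label{dj}
\partial_jF(\eta)=F(\eta-\delta_x+\delta_{x+e})-F(\eta)=(D_{x+e}-D_x)F(\eta-\delta_x),
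\end{equation}
and $\partial_jF(\eta)=0$ otherwise. Then $L=\sum_jc_j\partial_j$. We also write $\Gamma(F,F')=\sum_jc_j\,\partial_jF\,\partial_jF'$.

Unless stated otherwise, constants $C$ depend only on $d$ and $R$. For an observable $f$, the notation $C_f$ stands for $\sup_{y,\eta}|D_yf(\eta)|$ times a constant depending on $d$, $R$ and the range of $f$. These constants are uniform in $a\leq a_0$.

\subsubsection{Kernels}
Throughout the paper,
$$\eps=10^{-3},\qquad T=1+t,\qquad S=1+s,$$
$$k_t(x)=T^{-d/2}\big(1+|x|/\sqrt T\big)^{-2d-3},\qquad \bar k_t(x)=T^{-d/2}\big(1+|x|/\sqrt T\big)^{-d-1}.$$
The sums of $k_t$ and $\bar k_t$ over $\Z^d$ are bounded above and below. Splitting the convolution at distance $|x|/2$ from the origin gives $k_s*k_t\leq Ck_{s+t}$ and $\bar k_s*\bar k_t\leq C\bar k_{s+t}$.

On $\Z^\nu$, we denote by $\nabla_l$ the forward difference in direction $l$, and we set $\Delta_l=-\nabla_l^*\nabla_l$ and $\Delta=\sum_l\Delta_l$. Let $G_t$ be the kernel of $e^{t\Delta}$. Integration by parts in its Fourier representation gives the standard bound on its differences of order $n\leq2$: for every $M$,
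\begin{equation}\label{heat}
|\nabla^nG_t(\xi)|\leq C_MT^{-(\nu+n)/2}\big(1+|\xi|/\sqrt T\big)^{-M}.
\end{equation}
The same bound holds with $\Delta$ replaced by $\sum_l\kappa_l\Delta_l$, where $\frac12\leq\kappa_l\leq\frac32$.

\subsection{Known results about the dynamics and the Poisson measures}

With finitely many particles, the process is a Markov chain with bounded rates. It is extended to $\Omega$ as in \cite{LSp,An}. Since the rates are local and Lipschitz, the basic coupling satisfies $\E\|\eta_t-\zeta_t\|\leq e^{Ct}\|\eta_0-\zeta_0\|$. The processes started from the restrictions of $\eta\in\Omega$ to large boxes therefore converge in $L^1$, and the limit is a Markov process whose semigroup $P_t$ preserves $\cL$. Moreover $L\eta(x)^4\leq C(1+\sum_{|y-x|\leq1}\eta(y)^4)$, so that $\E\eta_t(x)^4$ stays bounded along this approximation. The Kolmogorov equation $\partial_tP_tF=LP_tF=P_tLF$, for $F\in\cL$, passes to the limit. So does the formula
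\begin{equation}\label{cov}
P_t(ff')-P_tf\,P_tf'=\int_0^tP_{t-s}\Gamma(P_sf,P_sf')\,ds
\end{equation}
for observables $f,f'$.

We use three classical properties of Poisson variables. For $F\in\cL$,
\begin{equation}\label{poisson}
\Var_{\pi_\rho}(F)\leq\rho\sum_y\pi_\rho\big((D_yF)^2\big),\qquad \pi_\rho\big(\eta(y)F(\eta-\delta_y)\big)=\rho\,\pi_\rho(F).
\end{equation}
If $\zeta_\theta$ has independent Poisson coordinates of mean $\theta$ in a finite set $\Lambda$, and vanishes elsewhere, then
\begin{equation}\label{poisder}
\frac{d}{d\theta}\E F(\eta+\zeta_\theta)=\sum_{y\in\Lambda}\E D_yF(\eta+\zeta_\theta).
\end{equation}
We will combine this with the elementary inequality, valid for $\theta>0$,
\begin{equation}\label{interp}
|\psi'(0)|\leq\theta^{-1}\big(|\psi(0)|+|\psi(\theta)|\big)+\theta\,\mathrm{Lip}(\psi').
\end{equation}

\subsection{Derivatives of the solution of the Kolmogorov equation}

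Up to a factor $T^\eps$, adding or moving a particle has the same effect as for independent walks, whatever the configuration is.

\begin{lemma}\label{main}
There exists $a_0=a_0(d,R)>0$ such that the following bounds hold everywhere on $\Omega$, for $a\leq a_0$ and $t\geq0$. For $F\in\cL$, $y\in\Z^d$ and $e=\pm e_i$,
\begin{align}
|D_yP_tF|&\leq CT^{\eps}\sum_xk_t(x-y)\big(P_t|D_xF|^2\big)^{1/2},\label{E1}\\
|(D_{y+e}-D_y)P_tF|&\leq CT^{\eps-1/2}\sum_xk_t(x-y)\big(P_t|D_xF|^2\big)^{1/2}.\label{E2}
\end{align}
For an observable $f$ and a finite set $\Lambda\subset\Z^d$,
\begin{align}
\Big|\sum_{y,z\in\Lambda}D_yD_zP_tf\Big|&\leq C_fT^\eps,\label{E3}\\
\int_0^t\sum_xk_t(x)\Big|\sum_{y\in\Lambda}D_yP_s\tau_xf\Big|\,ds&\leq C_fT.\label{E4}
\end{align}
\end{lemma}

In particular, for an observable $f$,
\begin{equation}\label{Eloc}
|D_yP_tf|\leq C_fT^\eps k_t(y),\qquad |(D_{y+e}-D_y)P_tf|\leq C_fT^{\eps-1/2}k_t(y).
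\end{equation}

\section{Proof of the result on stationary states}\label{secstat}

In this section $f$ is an observable. We define
$$\bar f_t(\rho)=\pi_\rho(P_tf),\qquad m_t=P_tf_0,\qquad A_t(\eta)=1+\sum_x\bar k_t(x)\eta(x).$$
Thus $\tau_xm_t(\eta)=\E_\eta\eta_t(x)$. The function $m_t$ plays the role of the slow variable.

\subsection{Comparison with a Poisson state}

\begin{lemma}\label{lemmean}
For $\eta\in\Omega$, $e=\pm e_i$, and any finitely supported $\lambda:\Z^d\to[-1,1]$,
\begin{gather*}
\tau_xm_t\leq CT^\eps(k_t*\eta)(x),\qquad |\tau_{x+e}m_t-\tau_xm_t|\leq CT^{\eps-1/2}(k_t*\eta)(x),\\
\Var_\eta\Big(\sum_x\lambda(x)\eta_t(x)\Big)\leq CT^{3\eps}\sum_x|\lambda(x)|(k_t*\eta)(x).
\end{gather*}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{Eloc}, by adding the particles one at a time to the empty configuration. For the second one, we pass from $\eta$ to $\tau_e\eta$ by moving each particle one step. Finally let $F=\sum_x\lambda(x)\eta(x)$. By \eqref{dj}, \eqref{E2} and $k_s*|\lambda|\leq C$,
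$$\Gamma(P_sF,P_sF)\leq CS^{2\eps-1}\sum_y\eta(y)(k_s*|\lambda|)(y).$$
We insert this in \eqref{cov}, and use the first bound at time $t-s$ and $k_s*k_{t-s}\leq Ck_t$.
\end{proof}

Given $s\geq0$, we partition $\Z^d$ into cubes $Q$ of side $\ell=\lceil S^{1/3}\rceil$, and choose a point $x_Q$ in each of them. We write $\eta(Q)=\sum_{x\in Q}\eta(x)$.

\begin{lemma}\label{lemcomp}
For all $\eta\in\Omega$ and $\rho\geq0$,
$$|P_sf(\eta)-\bar f_s(\rho)|\leq C_fS^\eps\Big((1+\rho)S^{-1/6}+\sum_Qk_s(x_Q)\,|\eta(Q)-\rho\ell^d|\Big).$$
\end{lemma}

\begin{proof}
The values of $k_s$ in a cube are comparable. Given $\eta$ and $\zeta$, we move all their particles in $Q$ to $x_Q$, in at most $d\ell$ steps each. We then add or remove particles at $x_Q$ to make the two configurations equal. By \eqref{Eloc},
$$|P_sf(\eta)-P_sf(\zeta)|\leq C_fS^\eps\sum_Qk_s(x_Q)\Big(|\eta(Q)-\zeta(Q)|+S^{-1/6}\big(\eta(Q)+\zeta(Q)\big)\Big).$$
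We integrate with respect to $\pi_\rho(d\zeta)$. The result follows from $\sum_Q\ell^dk_s(x_Q)\leq C$ and from $\pi_\rho|\zeta(Q)-\rho\ell^d|\leq(\rho\ell^d)^{1/2}\leq(1+\rho)\ell^dS^{-1/6}$.
\end{proof}

\subsection{Construction of $\mu_\rho$}

The measure $\pi_\rho P_t$ is translation invariant. It has density $\rho$, because $Lf_0=\sum_i(\tau_{e_i}g_i+\tau_{-e_i}g_i-2g_i)$. By Lemma \ref{lemmean}, \eqref{poisson} and \eqref{E1}, the variance of $\eta(Q)$ under this measure is at most $CT^{3\eps}\rho\ell^d$. Integrating Lemma \ref{lemcomp}, we get for $t\leq S$
$$|\bar f_{s+t}(\rho)-\bar f_s(\rho)|\leq C_f(1+\rho)S^{3\eps-1/6}.$$
Summation over dyadic values of $S$ shows that $\bar f_s(\rho)$ has a limit $\bar f(\rho)$, and that
\begin{equation}\label{rate}
|\bar f_s(\rho)-\bar f(\rho)|\leq C_f(1+\rho)S^{-1/7}.
\end{equation}

Next, \eqref{cov}, \eqref{poisson}, \eqref{Eloc} and $\sum_yk_s(y)^2\leq CS^{-d/2}$ give, for all $r\geq0$,
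\begin{equation}\label{varr}
\Var_{\pi_\rho P_r}(P_tf)=\Var_{\pi_\rho}(P_{t+r}f)+\int_t^{t+r}\pi_\rho P_{t+r-s}\Gamma(P_sf,P_sf)\,ds\leq C_f^2\rho\,T^{2\eps-d/2}.
\end{equation}
With $t=0$ and $f=f_0$, this bounds the second moments of $\pi_\rho P_r$ uniformly in $r$. Hence $\pi_\rho P_r$ converges weakly to a translation invariant measure $\mu_\rho$ of density $\rho$, and $\mu_\rho(f)=\bar f(\rho)$ for every observable.

A function of $\cL$ is a limit of observables in $L^1$, uniformly over translation invariant measures of density $\rho$. The convergence therefore extends to $\cL$. Applied to $P_tf$, it shows that $\mu_\rho$ is invariant. Applied to truncated squares, it turns \eqref{varr} into
\begin{equation}\label{varmu}
\Var_{\mu_\rho}(P_tf)\leq C_f^2\rho\,T^{2\eps-d/2}.
\end{equation}
We can now integrate \eqref{cov} with respect to $\mu_\rho$ and let $t\to\infty$:
\begin{equation}\label{covmu}
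\Cov_{\mu_\rho}(f,\tau_xf')=\int_0^\infty\mu_\rho\big(\Gamma(P_tf,\tau_xP_tf')\big)\,dt.
\end{equation}
The integrand is bounded by $C_fC_{f'}\rho\,T^{2\eps-1}k_t(x)$. By dominated convergence the covariance goes to $0$ as $|x|\to\infty$, so $\mu_\rho$ is mixing.

\subsection{The averaged coefficients}

\begin{lemma}\label{lemreg}
The function $\bar f$ is of class $C^1$ on $[0,\infty)$, we have $|\bar f'|\leq C_f$, and for all $\rho,\rho'\geq0$
\begin{equation}\label{taylor}
|\bar f(\rho')-\bar f(\rho)-\bar f'(\rho)(\rho'-\rho)|\leq C_f(1+\rho)|\rho'-\rho|^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{poisder} twice and let $\Lambda$ increase to $\Z^d$. By \eqref{Eloc} and \eqref{E3},
$$\bar f_t'(\rho)=\sum_y\pi_\rho(D_yP_tf),\qquad \mathrm{Lip}(\bar f_t')\leq C_fT^\eps.$$
In the same way, integrating \eqref{E4} with respect to $\pi_\rho$ and using translation invariance, we get $\int_0^t|\bar f_s'(\rho)|\,ds\leq C_fT$. Hence $\bar f=\lim t^{-1}\int_0^t\bar f_s\,ds$ is Lipschitz with constant $C_f$.

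For $t\leq t'\leq2t+1$, we apply \eqref{interp} to $(\bar f_{t'}-\bar f_t)(\rho+\cdot)$ with $\theta=T^{-1/14}$. By \eqref{rate}, this gives $|\bar f_{t'}'(\rho)-\bar f_t'(\rho)|\leq C_f(1+\rho)T^{\eps-1/14}$. Therefore $\bar f$ is $C^1$, and $|\bar f_t'-\bar f'|\leq C_f(1+\rho)T^{-1/15}$. If $0<|\rho'-\rho|\leq1$, the choice $T=|\rho'-\rho|^{-15}$ yields
$$|\bar f'(\rho')-\bar f'(\rho)|\leq C_f(1+\rho)|\rho'-\rho|^{1/2}.$$
This also holds for $|\rho'-\rho|>1$, since $\bar f'$ is bounded, and \eqref{taylor} follows.
\end{proof}

For $f=b_i$ we obtain $|\Phi_i'-1|\leq Ca$. We decrease $a_0$ so that this is at most $1/(2d)$.

\subsection{Local equilibrium}

\begin{propo}\label{LE}
For all $t\geq0$, we have $|P_tf-\bar f(m_t)|\leq C_fT^{-1/10}A_t$ everywhere on $\Omega$.
\end{propo}

\begin{proof}
Fix $\eta$, and set $s=\min(t/2,t^{3/4})$, $r=t-s$ and $\rho=m_r(\eta)$. Then $S$ is comparable to $T^{3/4}$, so that $S^{-1/6}$ and $(S/T)^{1/2}$ are both comparable to $T^{-1/8}$. We also have
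$$(k_r*\eta)(x)\leq C\big(1+|x|/\sqrt T\big)^{d+1}A_t(\eta).$$
Put $J_Q=1+|x_Q|/\sqrt S$. Lemma \ref{lemmean} gives $1+\rho\leq CT^\eps A_t$ and
$$\max_{x\in Q}|\tau_xm_r-\rho|\leq CT^\eps(S/T)^{1/2}J_Q^{d+2}A_t,\qquad \Var_\eta(\eta_r(Q))\leq CT^{3\eps}\ell^dJ_Q^{d+1}A_t.$$
Hence $\E_\eta|\eta_r(Q)-\rho\ell^d|\leq C\ell^dT^{2\eps-1/8}J_Q^{d+2}A_t$. Moreover $\sum_Q\ell^dk_s(x_Q)J_Q^{d+2}\leq C$. Since $P_tf(\eta)=\E_\eta P_sf(\eta_r)$, Lemma \ref{lemcomp} and \eqref{rate} give
$$|P_tf(\eta)-\bar f(\rho)|\leq C_f\big(T^{3\eps-1/8}+T^{\eps-3/28}\big)A_t\leq C_fT^{-1/10}A_t.$$
For $f=f_0$, this bounds $|m_t(\eta)-\rho|$. We conclude because $\bar f$ is Lipschitz.
\end{proof}

Let now $\mu$ be invariant, with $\sup_x\mu(\eta(x))<\infty$. Then $\mu(A_t)$ is bounded, so that
$$\mu(f)=\mu(P_tf)=\mu\big(\bar f(m_t)\big)+O(T^{-1/10}).$$
Under $\mu$, the nonnegative variables $m_t$ have constant mean. Along a sequence of times going to infinity, their laws thus converge to a probability measure $\vartheta$. If $f$ is bounded, then $\bar f$ is bounded and continuous, and we get $\mu(f)=\int\mu_\rho(f)\,\vartheta(d\rho)$. This ends the proof of Theorem \ref{thstat}.

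\section{Proof of the result on correlations}\label{seccorr}

We fix $\rho>0$, and in this section constants may depend on $\rho$ and on the observables. By \eqref{covmu}, we need an expansion of $m_t$ in the seminorms
$$\|F\|_j=\mu_\rho\big(c_j(\partial_jF)^2\big)^{1/2}.$$

\subsection{Centered observables}

We first improve on \eqref{Eloc} when the average of $f$ vanishes to first order at $\rho$.

\begin{lemma}\label{lemBG}
Let $f$ be an observable with $\bar f(\rho)=\bar f'(\rho)=0$. For every jump $j=(y,e)$,
$$\|P_tf\|_j\leq CT^{-1/2-1/72}\,\bar k_t(y).$$
\end{lemma}

\begin{proof}
\emph{Step 1: differentiation of the local equilibrium estimate.} We claim that on $\Omega$
\begin{equation}\label{W}
\sum_x|D_xP_tf|\leq CW_t,\qquad\text{where }W_t=T^{-1/32}A_t+T^{1/15}|m_t-\rho|.
\end{equation}
By \eqref{Eloc} the left-hand side is at most $CT^\eps$, so we may assume $|m_t(\eta)-\rho|\leq1$. Proposition \ref{LE} and \eqref{taylor} give, everywhere on $\Omega$,
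\begin{equation}\label{small}
|P_tf|\leq C\big(T^{-1/10}A_t+|m_t-\rho|^{3/2}\big).
\end{equation}
Let $\Lambda$ be finite and $\psi(\theta)=\E P_tf(\eta+\zeta_\theta)$, with $\zeta_\theta$ as in \eqref{poisder}. Then $\psi'(0)=\sum_{x\in\Lambda}D_xP_tf(\eta)$, and $|\psi''|\leq CT^\eps$ by \eqref{E3}. Take $\theta=T^{-1/15}$. We have $\E A_t(\eta+\zeta_\theta)\leq CA_t(\eta)$, and by \eqref{Eloc}
$$\E|m_t(\eta+\zeta_\theta)-m_t(\eta)|^2\leq CT^{2\eps}(\theta^2+\theta T^{-d/2})\leq CT^{2\eps}\theta^2.$$
Hence \eqref{small} and \eqref{interp} yield
$$|\psi'(0)|\leq C\big(T^{-1/30}A_t+T^{1/15}|m_t-\rho|^{3/2}+T^{3\eps/2-1/30}+T^{\eps-1/15}\big)\leq CW_t.$$
We obtain \eqref{W} by letting $\Lambda$ increase to the set where $D_xP_tf(\eta)$ is positive, and then to the set where it is negative.

\emph{Step 2: estimate of $W_t$.} By \eqref{varmu}, $\mu_\rho(W_t^2)^{1/2}\leq CT^{-1/32}$. Moreover $W_t\in\cL$ and $|D_xW_t|\leq CT^{1/15+\eps-d/2}$. By \eqref{E1}, it follows that $|D_yP_tW_t|\leq CT^{-1/32}$. The Cauchy--Schwarz inequality and the invariance of $\mu_\rho$ then give
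\begin{equation}\label{palm}
\mu_\rho\big(\eta(y)\,P_tW_t(\eta-\delta_y)\big)\leq CT^{-1/32}.
\end{equation}

\emph{Step 3: conclusion.} We apply \eqref{E2} to $F=P_tf$, at the configuration $\eta-\delta_y$. We use $|D_xF|^2\leq CT^\eps k_t(x)|D_xF|$, then the Cauchy--Schwarz inequality in $x$ and \eqref{W}:
$$|\partial_jP_{2t}f(\eta)|^2\leq CT^{3\eps-1}\Big(\sum_xk_t(x-y)^2k_t(x)\Big)P_tW_t(\eta-\delta_y).$$
The sum is at most $CT^{-d/2}k_t(y)\leq C\bar k_t(y)^2$. Since $\frac1{32}-3\eps>\frac1{36}$, the result follows from \eqref{palm}.
\end{proof}

\subsection{The asymptotic expansion}

Let $\bar G_t$ be the heat kernel of $\sum_i\kappa_i\Delta_i$ on $\Z^d$. The solution of the linearized averaged problem is $u_0(t,\eta)=\sum_x\bar G_t(x)\eta(x)$. The observables
$$f_i=g_i-\Phi_i(\rho)-\kappa_i(f_0-\rho),\qquad 1\leq i\leq d,$$
satisfy the assumption of Lemma \ref{lemBG}. Since $\sum_x\Delta_i\bar G_t(x)=0$, we have $(L-\partial_t)u_0=\sum_{x,i}\Delta_i\bar G_t(x)\tau_xf_i$. Differentiating $s\mapsto P_su_0(t-s)$, we obtain
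\begin{equation}\label{expansion}
m_t=u_0(t)+u_1(t),\qquad u_1(t)=\int_0^t\sum_{x,i}\Delta_i\bar G_{t-s}(x)\,P_s\tau_xf_i\,ds.
\end{equation}

Let $j=(y,e)$. When $c_j>0$, we have $\partial_ju_0(t)=\bar G_t(y+e)-\bar G_t(y)$, so $\|u_0(t)\|_j\leq CT^{-1/2}\bar k_t(y)$. The corrector is smaller: by \eqref{heat}, Lemma \ref{lemBG} and translation invariance,
$$\|u_1(t)\|_j\leq C\int_0^t(1+t-s)^{-1}S^{-1/2-1/72}(\bar k_{t-s}*\bar k_s)(y)\,ds\leq CT^{-1/2-1/80}\,\bar k_t(y).$$

We insert \eqref{expansion} in \eqref{covmu}, with $f=f'=f_0$. The terms containing $u_1$ are bounded by
\begin{equation}\label{err}
C\int_0^\infty T^{-1-1/80}\,\bar k_t(x)\,dt\leq C|x|^{-d-1/40},
\end{equation}
as one sees by splitting the integral at $T=|x|^2$. For the remaining term, we use $\mu_\rho(c_j)=\Phi_i(\rho)$ for $e=\pm e_i$, and a summation by parts:
$$\mu_\rho\big(\Gamma(u_0(t),\tau_xu_0(t))\big)=-2\sum_i\Phi_i(\rho)\Delta_i\bar G_{2t}(x).$$
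Therefore
\begin{equation}\label{discrete}
\Cov_{\mu_\rho}(\eta(0),\eta(x))=-\sum_i\Phi_i(\rho)\int_0^\infty\Delta_i\bar G_t(x)\,dt+O(|x|^{-d-1/40}).
\end{equation}

Let $\mathcal G_t(x)=(\kappa_1\cdots\kappa_d)^{-1/2}(4\pi t)^{-d/2}e^{-|x|_\rho^2/4t}$. For $t\geq1$, comparison of the Fourier transforms gives $|\Delta_i\bar G_t-\partial_i^2\mathcal G_t|\leq Ct^{-d/2-2}$ on $\Z^d$. Both functions satisfy the bound \eqref{heat} with $n=2$. Taking a geometric mean, we bound their difference by $CT^{-3/2}\bar k_t(x)$. The times $t\leq1$ contribute $O(|x|^{-d-1})$ to both integrals. By \eqref{err}, we may thus replace $\Delta_i\bar G_t$ by $\partial_i^2\mathcal G_t$ in \eqref{discrete}. Finally, for $x\neq0$,
$$-\int_0^\infty\partial_i\mathcal G_t(x)\,dt=\frac{x_i}{\kappa_i\,\omega_d\sqrt{\kappa_1\cdots\kappa_d}\,|x|_\rho^d},$$
and one more derivative gives \eqref{quad}. On the $l$-th axis, the sum in \eqref{quad} equals $\sum_i\chi_i-d\chi_l$. Hence the leading term can vanish identically only if the $\chi_i$ are equal, and it clearly does in that case.

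\subsection{The amplitude}

Let $b_i=a\beta_i$, and let $L^0$ be the generator for $a=0$. By \eqref{dj} and \eqref{poisson}, $\pi_\rho(L^0F)=0$ for $F\in\cL$. Together with \eqref{Eloc}, this gives
$$|\partial_t\pi_\rho(P_t\beta_i)|=\big|\pi_\rho\big((L-L^0)P_t\beta_i\big)\big|\leq Ca.$$
By \eqref{rate}, $|\bar\beta_i(\rho)-B_i(\rho)|\leq C(aT+T^{-1/7})$ for every $t$. Hence $\bar\beta_i\to B_i$ pointwise as $a\to0$. Since \eqref{taylor} is uniform in $a$, we also have $\bar\beta_i'(\rho)\to B_i'(\rho)$. Now $\chi_i=(\rho+a\bar\beta_i(\rho))/(1+a\bar\beta_i'(\rho))$, which gives \eqref{ampl} and ends the proof of Theorem \ref{thcorr}.

\section{Proof of the hydrodynamic limit}\label{sechydro}

In this section, constants may depend on $t_0$, $K$ and $\varphi$, and $\|\cdot\|_2$ is the norm of $L^2((0,t_0)\times\R^d)$. By the Fourier transform and Young's inequality in time, the solution of $\partial_tw=\sum_i\partial_i^2(w+r_i)$ satisfies
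\begin{equation}\label{maxreg}
\|w\|_2\leq C\|w_0\|_{H^{-1}}+\sum_i\|r_i\|_2.
\end{equation}
We have $\Phi_i(\rho)=\rho+\bar b_i(\rho)$, where $\bar b_i(0)=0$ and $\mathrm{Lip}(\bar b_i)\leq1/(2d)$. We extend $\bar b_i$ by $0$ to negative values. Existence and uniqueness for \eqref{pde} then follow from \eqref{maxreg} and the contraction principle.

We condition on $\eta=\eta_0^N$. With $s=N^2t$ and $x=\lfloor Nu\rfloor$, we define
$$m^N(t,u)=\tau_xm_s(\eta),\qquad g_i^N(t,u)=P_s\tau_xg_i(\eta),\qquad \tilde g_i^N(t,u)=\int_{-1}^1(1-|v|)\,g_i^N(t,u+ve_i/N)\,dv.$$
The derivative $\partial_i^2\tilde g_i^N$ is the second difference quotient of $g_i^N$ with step $e_i/N$. The Kolmogorov equation therefore reads
$$\partial_tm^N=\sum_i\partial_i^2\big(\Phi_i(m^N)+r_i\big),\qquad r_i=\tilde g_i^N-\Phi_i(m^N),\qquad m^N(0)=\varrho_0^N.$$

The number $\tilde g_i^N(t,u)$ is a convex combination of the $P_s\tau_{x'}g_i(\eta)$ with $|x'-x|\leq1$. Proposition \ref{LE} and Lemma \ref{lemmean} give $|r_i|\leq CS^{-1/10}\tau_xA_s(\eta)$. Since $g_i\leq\frac32f_0$, Lemma \ref{lemmean} also gives $|r_i|\leq CS^\eps(k_s*\eta)(x)$. We multiply these two bounds. By the assumptions on $\eta_0^N$, we have $\E(\tau_xA_s)^2\leq C$ and $\sum_x(\E\eta(x)^2)^{1/2}\leq CN^d$. Hence
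$$\E\|r_i\|_2^2\leq C\int_0^{t_0}(1+N^2t)^{\eps-1/10}\,dt\leq CN^{-2/11}.$$

We apply \eqref{maxreg} to $w=m^N-\rho$, and absorb the terms $\bar b_i(m^N)-\bar b_i(\rho)$ in the left-hand side. This bounds $\|w\|_2$, and testing the equation for $w$ against $\varphi$ then gives
$$\sup_{t\leq t_0}|\la w_t,\varphi\ra|\leq C\Big(\|\varrho_0^N-\rho_0\|_{H^{-1}}+\sum_i\|r_i\|_2\Big).$$
Finally, the variance bound of Lemma \ref{lemmean} gives $\E\la\varrho_t^N-m^N(t),\varphi\ra^2\leq CN^{6\eps-d}$. Theorem \ref{thhydro} follows.

\section{Proof of Lemma \ref{main}}\label{secmain}

For $F\in\cL$, the functions $D_xF$ are continuous and uniformly bounded on $\Omega$. It is therefore enough to prove the lemma for finite configurations, with constants independent of the number of particles. When this number is fixed, $F$ is bounded and $L$ is a bounded operator.

\subsection{Equations for the derivatives}

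For a jump $j=(x,e)$ and $y\in\Z^d$, we define
$$\Theta_{j,y}F=(D_{x+e}-D_x)F+\partial_j(D_y-D_x)F.$$
Then
\begin{equation}\label{key}
\partial_jF(\eta+\delta_y)=\Theta_{j,y}F(\eta)\qquad\text{whenever $\eta+\delta_y$ has a particle at $x$.}
\end{equation}
Indeed, for $y=x$ this is \eqref{dj}. Otherwise $\eta(x)\geq1$, so that $\partial_j(D_y-D_x)F(\eta)=\partial_jF(\eta+\delta_y)-\partial_jF(\eta+\delta_x)$, and we use \eqref{dj} again.

With $\Psi=\partial_jF$, the discrete Leibniz rule reads
\begin{align*}
D_y(c_j\Psi)&=c_jD_y\Psi+D_yc_j\,\Psi(\cdot+\delta_y),\\
D_yD_z(c_j\Psi)&=c_jD_yD_z\Psi+D_yc_j\,D_z\Psi(\cdot+\delta_y)+D_zc_j\,D_y\Psi(\cdot+\delta_z)+D_yD_zc_j\,\Psi(\cdot+\delta_y+\delta_z).
\end{align*}
Set $(y',z')=(z,y)$ if $z=x$, and $(y',z')=(y,z)$ otherwise. If $c_j(\eta)$, $D_yc_j(\eta)$ or $D_yD_zc_j(\eta)$ is nonzero, then $\eta$, $\eta+\delta_y$ or $\eta+\delta_{y'}$ respectively has a particle at $x$. At such configurations $\partial_j$ commutes with the operators $D$. Using \eqref{key}, we get
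\begin{align}
D_yLF&=LD_yF+\sum_jD_yc_j\,\Theta_{j,y}F,\label{com1}\\
D_yD_zLF&=LD_yD_zF+\sum_j\Big(D_yc_j\,\Theta_{j,y}D_zF+D_zc_j\,\Theta_{j,z}D_yF+D_yD_zc_j\,\Theta_{j,y'}(F+D_{z'}F)\Big).\label{com2}
\end{align}

We only need the structure of these formulas. We view an element of $\Z^d$ or $\Z^{2d}$ as a list of one or two sites. For $\xi\in\Z^{2d}$ and $\xi'\in\Z^d$, we write $|\xi-\xi'|$ for $|\xi-(\xi',\xi')|$.

\begin{defi}\label{adm}
An operator acting on functions $w(\xi',\eta)$ is \emph{admissible} if it has the form
$$\cQ w(\xi)=\sum_{\xi',l}\mathsf A_l(\xi,\xi')\,\Delta_lw(\xi')+\sum_j\sum_{\xi',l}\mathsf B_{j,l}(\xi,\xi')\,\partial_j\nabla_lw(\xi'),$$
where the coefficients are functions of $\eta$ such that:
\begin{enumerate}
\item they are bounded by $Ca$, and vanish unless $|\xi-\xi'|\leq C$;
\item for $j=(x,e)$, the coefficient $\mathsf B_{j,l}(\xi,\xi')$ vanishes unless $\eta(x)\geq1$ and the site of $\xi'$ on which $\nabla_l$ acts is within distance $C$ of $x$.
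\end{enumerate}
\end{defi}

Let $p(t,y,\eta)=D_yP_tF(\eta)$ and $q(t,y,z,\eta)=D_yD_zP_tF(\eta)$. We claim that there are admissible operators $\cQ_1,\cQ_2,\cQ_3$, independent of $F$, such that
\begin{equation}\label{pq}
\partial_tp=(L+\Delta+\cQ_1)p,\qquad \partial_tq=(L+\Delta+\cQ_2)q+\cQ_3p.
\end{equation}
To see this, write $D_yc_j=1_{\{y=x\}}+D_y\tau_xb_i$ and $D_yD_zc_j=D_yD_z\tau_xb_i$ in \eqref{com1} and \eqref{com2}. The indicator functions produce the Laplacians, since $\Theta_{j,x}=D_{x+e}-D_x$. The other coefficients are bounded by $2a$, and vanish unless the sites of differentiation are within distance $R$ of $x$. They are the same for $e=e_i$ and $e=-e_i$. The first part of $\Theta_{j,y}$, summed over these two directions, therefore gives a second difference $\Delta_i$ at $x$. In the second part, which vanishes if $\eta(x)=0$, we write $D_y-D_x$ as a sum of first differences along a shortest path from $x$ to $y$. By the symmetry of $q$, we can let $\Theta_{j,y}$ act on its first site and $\Theta_{j,z}$ on its second site. This proves the claim.

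\subsection{The variation processes}

Let $Z_j(t)$ be the number of jumps $j$ up to time $t$, minus $\int_0^tc_j(\eta_s)\,ds$. These are orthogonal martingales, with brackets $\int_0^tc_j(\eta_s)\,ds$. For an admissible $\cQ$ and an adapted process $h$, we set
\begin{equation}\label{UV}
U_l=\sum_\xi h_{t-}(\xi)\mathsf A_l(\xi,\cdot),\qquad V_{j,l}=\sum_\xi h_{t-}(\xi)\mathsf B_{j,l}(\xi,\cdot),
\end{equation}
$$d\cN(\cQ,h)=\sum_l\Delta_lU_l\,dt+\sum_{j,l}c_j^{-1}\,\nabla_l^*V_{j,l}\,dZ_j.$$
All coefficients are evaluated at $\eta_{t-}$. The last sum is restricted to the jumps with $c_j>0$, and these satisfy $c_j\geq1/2$. We define $h$ and $v$ on $\Z^d$, and $H$ on $\Z^{2d}$, by
\begin{equation}\label{var}
\begin{aligned}
dh&=\Delta h\,dt+d\cN(\cQ_1,h),\\
dH&=\Delta H\,dt+d\cN(\cQ_2,H),\\
dv&=\Delta v\,dt+d\cN(\cQ_1,v)+d\cN(\cQ_3,H),
\end{aligned}
\end{equation}
with $h_0$ and $H_0$ finitely supported, and $v_0=0$.

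Between two jumps, \eqref{var} is a linear differential equation with bounded coefficients of finite range. Each jump applies a bounded operator of finite range, and the number of jumps is dominated by a Poisson variable. The solutions therefore exist, and their exponentially weighted $\ell^1$ norms have moments of all orders, locally uniformly in time.

\begin{lemma}\label{lemdual}
For all $t\geq0$,
\begin{align*}
\la h_0,p(t,\cdot,\eta)\ra&=\E_\eta\la h_t,p(0,\cdot,\eta_t)\ra,\\
\la H_0,q(t,\cdot,\eta)\ra&=\E_\eta\big[\la H_t,q(0,\cdot,\eta_t)\ra+\la v_t,p(0,\cdot,\eta_t)\ra\big].
\end{align*}
\end{lemma}

\begin{proof}
Let $w$ be bounded. A jump $j$ increases $h$ by $J=c_j^{-1}\sum_l\nabla_l^*V_{j,l}$. Together with the compensator in $Z_j$, it contributes
$$c_j\la h+J,\partial_jw\ra=\la h,c_j\partial_jw\ra+\sum_l\la V_{j,l},\partial_j\nabla_lw\ra$$
to the drift of $\la h_s,w(\cdot,\eta_s)\ra$. The whole drift is thus $\la h,(L+\Delta+\cQ_1)w\ra$. In the same way, the drift is $\la H,(L+\Delta+\cQ_2)w\ra$ for $H$, and $\la v,(L+\Delta+\cQ_1)w\ra+\la H,\cQ_3w\ra$ for $v$. By \eqref{pq}, the processes
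$$\la h_s,p(t-s,\cdot,\eta_s)\ra\quad\text{and}\quad\la H_s,q(t-s,\cdot,\eta_s)\ra+\la v_s,p(t-s,\cdot,\eta_s)\ra$$
are martingales on $[0,t]$.
\end{proof}

\subsection{Conclusion}

The following bounds are proved in the Appendix.

\begin{propo}\label{propvar}
If $a$ is small enough, depending only on $d$ and $R$, the following holds for every finite initial configuration.
\begin{enumerate}
\item If $h_0=\delta_y$, then $\E h_t(x)^2\leq CT^\eps k_t(x-y)^2$.
\item If $h_0=\delta_{y+e}-\delta_y$, then $\E h_t(x)^2\leq CT^{\eps-1}k_t(x-y)^2$.
\item If $|H_0|\leq1$, then $\E H_t(y,z)^2+\E v_t(x)^2\leq CT^\eps$ for all $x,y,z$.
\item If $|h_0|\leq1$, then $\int_0^t\sum_xk_t(x)\,\E h_s(x)^2\,ds\leq CT$.
\end{enumerate}
\end{propo}

By Lemma \ref{lemdual} and the Cauchy--Schwarz inequality, (1) and (2) give \eqref{E1} and \eqref{E2}. For an observable $f$, the functions $D_xf$ and $D_yD_zf$ are bounded by $C_f$, and vanish unless $x,y,z$ are in the range of $f$. Hence (3) with $H_0=1_{\Lambda\times\Lambda}$ gives \eqref{E3}. Similarly, (4) with $h_0=1_\Lambda$ and the inequality $|h|\leq1+h^2$ give \eqref{E4}. This proves Lemma \ref{main}.

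\appendix

\section{Properties of the variation processes}

Let $u$ be one of the processes $h,H,v$, defined on $\Z^\nu$ with $\nu\in\{d,2d\}$. We allow random initial data with the integrability stated after \eqref{var}, so that the results below also apply after a shift of time. We fix $t>0$ and set $E(s,\xi)=\E u_s(\xi)^2$. We put $\sigma=\sup_{s\leq t,\,\xi}\E H_s(\xi)^2$ if $u=v$, and $\sigma=0$ otherwise.

Integrals without a specified domain are taken over $[0,t]\times\Z^\nu$, for the product of the Lebesgue and counting measures. For $X=(s,\xi)$ we write $\la X\ra=1+|s|^{1/2}+|\xi|$. The set where $\la X-X_0\ra\leq r$ has measure at most $Cr^{\nu+2}$. The symbol $\star$ denotes space-time convolution, with kernels vanishing at negative times.

Duhamel's formula gives
\begin{equation}\label{duh}
u=G*u_0+\sum_l\Delta_lG\star U_l+I,\qquad I_s=\sum_{j,l}\int_0^sc_j^{-1}\,\nabla_l^*G_{s-r}*V_{j,l}\,dZ_j(r).
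\end{equation}
For $u=v$, the functions $U_l$ and $V_{j,l}$ are the sums of the two contributions in \eqref{var}. By \eqref{UV} and Definition \ref{adm},
$$\E U_l^2+\E V_{j,l}^2\leq Ca^2\tilde E,\qquad\text{where }\tilde E(s,\xi)=\sigma+\sum_{|\xi'-\xi|\leq C}E(s,\xi').$$

We compute $\E I^2$ by the It\^o isometry, using $c_j^{-1}\leq2$. For fixed $j$ and $l$, the site on which $\nabla_l$ acts takes a bounded number of values in the support of $V_{j,l}$, and each value occurs for a bounded number of $j$. If $\nu=2d$, the other site is summed against the probability kernel $G^{(d)}$ of $\Z^d$, and we use Jensen's inequality. This gives
\begin{equation}\label{ito}
\E I^2\leq Ca^2\,\cK\star\tilde E,
\end{equation}
where $\cK(s,y)=|\nabla G_s^{(d)}(y)|^2$ if $\nu=d$, and $\cK(s,y,z)=|\nabla G_s^{(d)}(y)|^2G_s^{(d)}(z)+G_s^{(d)}(y)|\nabla G_s^{(d)}(z)|^2$ if $\nu=2d$. Here $|\nabla G|^2=\sum_l|\nabla_l^*G|^2$. By \eqref{heat}, for $0\leq s\leq t$ and every $M$,
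\begin{equation}\label{ker}
|\Delta_lG(X)|+\la X\ra^d\,\cK(X)\leq C_M\la X\ra^{-\nu-2}\big(1+\la X\ra/\sqrt T\big)^{-M}.
\end{equation}

\begin{propo}\label{weighted}
Let $-\nu-2<\gamma<d$, $\gamma'\in\R$, $X_0\in[0,t]\times\Z^\nu$, and
$$w(X)=\la X-X_0\ra^\gamma\big(1+\la X-X_0\ra/\sqrt T\big)^{\gamma'}.$$
There exist $a_1>0$ and $C$, depending only on $d,R,\gamma,\gamma'$, such that for $a\leq a_1$
$$\int wE\leq C\int w\,\big(\E(G*u_0)^2+\sigma\big).$$
\end{propo}

\begin{proof}
We first show that $U\mapsto\Delta_lG\star U$ is bounded on $L^2(w)$. It is a contraction of $L^2$, because its Fourier multiplier
$$\frac{-2(1-\cos\theta_l)}{\mathrm i\omega+\sum_{l'}2(1-\cos\theta_{l'})}$$
has modulus at most $1$. We cut it into blocks along the annuli $\{2^n\leq\la X-X_0\ra<2^{n+1}\}$, $n\geq0$. The blocks with $|n-n'|\leq1$ are uniformly bounded on $L^2(w)$, since $w$ varies by a bounded factor on adjacent annuli. If $|n-n'|\geq2$, points of the two annuli satisfy $\la X-X'\ra\geq2^{\max(n,n')-1}$. The last factor of \eqref{ker} then absorbs the second factor of $w$, and the Hilbert--Schmidt norm of the block on $L^2(w)$ is at most
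$$C\,2^{\gamma(n-n')/2}\,2^{-(\nu+2)\max(n,n')}\,2^{(\nu+2)(n+n')/2}\leq C\,2^{-(\nu+2-|\gamma|)|n-n'|/2}.$$
This is summable in $n-n'$, which proves the boundedness.

We next show that
\begin{equation}\label{Kw}
\int\cK(X-X')\,w(X)\,dX\leq Cw(X').
\end{equation}
The second factor of $w$ is again absorbed by \eqref{ker}. Let $r=\la X-X_0\ra$ and $r'=\la X'-X_0\ra$. If $\gamma\geq0$, we use $r\leq r'\la X-X'\ra$, and $\la\cdot\ra^{\gamma-\nu-2-d}$ is integrable because $\gamma<d$. If $\gamma<0$, the region $r\geq r'/2$ contributes at most $C(r')^\gamma$. In the region $r<r'/2$ we have $\la X-X'\ra\geq r'/2$, and the contribution is at most $C(r')^{-\nu-2-d}(r')^{\gamma+\nu+2}$. This proves \eqref{Kw}.

Finally, $w$ changes by a bounded factor under bounded shifts. Hence \eqref{duh} and \eqref{ito} give
$$\int wE\leq3\int w\,\E(G*u_0)^2+Ca^2\int w\,(E+\sigma).$$
The left-hand side is finite, so the term containing $E$ can be absorbed when $a$ is small.
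\end{proof}

From now on, we write $\psi(\xi)=(1+|\xi|/\sqrt T)^{4d+6}$. Note that $\psi(\xi+\xi')\leq\psi(\xi)\psi(\xi')$.

\begin{propo}\label{pointwise}
If $a$ is small enough, depending only on $d$ and $R$, then
$$E(t,\xi)\leq CT^{\eps/2}\Big(\sigma+T^{-\nu/2}\sum_{\xi'}\frac{E(0,\xi')}{\psi(\xi-\xi')}\Big).$$
\end{propo}

\begin{proof}
Take $X_0=(t,\xi)$, $\gamma=\eps-\nu-2$ and $\gamma'=-4d-7$. By \eqref{ker},
$$\int|\Delta_lG(X_0-X)|^2\,w(X)^{-1}\,dX\leq C,\qquad \cK(X_0-X)\leq Cw(X).$$
We evaluate \eqref{duh} at $X_0$, and use the Cauchy--Schwarz inequality, \eqref{ito} and Proposition \ref{weighted}. With $E_0=E(0,\cdot)$, Jensen's inequality gives $\E(G*u_0)^2\leq G*E_0$, so that
$$E(t,\xi)\leq C(G_t*E_0)(\xi)+C\int w\,(G*E_0+\sigma).$$
The first term is controlled by \eqref{heat}. Let $\tilde w(s,\xi'')=w(s,\xi'')\psi(\xi-\xi'')$. Summation over the annuli gives $\int w\leq\int\tilde w\leq CT^{\eps/2}$, which takes care of $\sigma$. It remains to bound the coefficient of $E_0(\xi')$, which satisfies
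$$\psi(\xi-\xi')\int_0^t\sum_{\xi''}w(s,\xi'')G_s(\xi''-\xi')\,ds\leq\int_0^t\sum_{\xi''}\tilde w(s,\xi'')\,(\psi G_s)(\xi''-\xi')\,ds.$$
For $s\leq t/2$, we use $\tilde w\leq CT^{(\eps-\nu-2)/2}$ and $\sum\psi G_s\leq C$. For $s\geq t/2$, we use $\psi G_s\leq CT^{-\nu/2}$ and the bound on $\int\tilde w$. Both parts are at most $CT^{(\eps-\nu)/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propvar}]
Only finitely many pairs $(\gamma,\gamma')$ are used, so the required smallness of $a$ depends only on $d$ and $R$.

We prove (1) and (2) together, with $n=0$ in the first case and $n=1$ in the second. For $t\leq1$, they follow from Proposition \ref{pointwise}. For $t\geq1$, we apply Proposition \ref{weighted} with $X_0=(0,y)$, $\gamma=d-\eps$ and $\gamma'=4d+6$. By \eqref{heat},
$$|(G*h_0)(X)|\leq C_M\la X-X_0\ra^{-d-n}\big(1+\la X-X_0\ra/\sqrt T\big)^{-M},$$
and therefore
$$\int wE\leq C\sum_{r\in\{1,2,4,\dots\}}r^{2-2n-\eps}\big(1+r/\sqrt T\big)^{-3}\leq CT^{1-n}.$$
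For $s\in[t/4,t/2]$, we have $w(s,x)\geq C^{-1}T^{(d-\eps)/2}\psi(x-y)$. There is thus a deterministic time $s$ in this interval such that
$$\sum_{x'}\psi(x'-y)E(s,x')\leq CT^{-n-(d-\eps)/2}.$$
We now apply Proposition \ref{pointwise} on $[s,t]$, noting that $1+t-s$ is comparable to $T$. Since $\psi(x-y)\leq\psi(x-x')\psi(x'-y)$, we obtain
$$E(t,x)\leq CT^{\eps-n-d}/\psi(x-y)=CT^{\eps-n}k_t(x-y)^2.$$

For (3), we have $\sum_{\xi\in\Z^{2d}}1/\psi(\xi)\leq CT^d$. Proposition \ref{pointwise} applied to $H$ gives $\E H_s(\xi)^2\leq CS^{\eps/2}$. We then apply it to $v$, with $v_0=0$ and $\sigma\leq CT^{\eps/2}$.

For (4), we apply Proposition \ref{weighted} with $X_0=(0,0)$, $\gamma=0$ and $\gamma'=-2d-3$. Then $w(s,x)$ is comparable to $T^{d/2}k_t(x)$, and $|G*h_0|\leq1$.
\end{proof}

\end{document}
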